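\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Hs}{{\mathbb H}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\cof}{cof}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Monge--Amp\`ere equation on the Heisenberg group]
{Regularity of solutions to the Monge--Amp\`ere equation on the Heisenberg group}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

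\section{Introduction}

The aim of this paper is to prove that convex solutions of the
Monge--Amp\`ere equation on the Heisenberg group $\Hs^1$ are smooth. The
equation is
\begin{equation}\label{MA}
\det \cH(u)=F(\xi,u,\nabla_H u),
\end{equation}
where $\nabla_Hu$ is the horizontal gradient and $\cH(u)$ is the symmetrized
horizontal Hessian. It includes the equation of prescribed horizontal Gauss
curvature, $F=k(\xi)(1+|\nabla_Hu|^2)^2$. We show that \emph{if $F$ is smooth
and positive, then every $\cH$--convex viscosity solution of \eqref{MA}, in any
open set, is $C^\infty$}, Theorem \ref{thm:main}. No hypothesis is made on
boundary values or strict convexity, and $F$ need not be monotone or convex in
any variable. In the Euclidean plane the corresponding theory goes back to
Aleksandrov \cite{Al} and Heinz \cite{He}. The result is false in $\Hs^n$ for
$n\ge2$, because Pogorelov's singular solutions in $\R^{2n}$ \cite{Po} are also
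solutions there.

Convex functions on Carnot groups were studied in \cite{DGN} and \cite{LMS}.
Guti\'errez and Montanari \cite{GM} proved maximum and comparison principles
for them in $\Hs^1$, and showed that $\det\cH(u)+12u_t^2$ extends as a measure
to all continuous $\cH$--convex functions; see \cite{GT}, \cite{TZ} and
\cite{BCK} for later developments. Bardi and Mannucci \cite{BM} obtained
existence and uniqueness of continuous viscosity solutions to the Dirichlet
problem for equations of type \eqref{MA}. Like all $\cH$--convex functions,
these solutions are Lipschitz in the horizontal directions and twice
differentiable almost everywhere \cite{GM2}. Further regularity has been
conditional: in \cite{CM} H\"older continuity of $\nabla_Hu$ is deduced from an
assumed engulfing property, and general theorems on nonlinear subelliptic
equations such as \cite{Me} start from a solution that is already classical. To
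our knowledge, even the continuity of $\nabla_Hu$ for $F\equiv1$ was open. The
obstacle is that \eqref{MA} is degenerate in two ways. Its ellipticity in the
horizontal directions is the very quantity to be estimated, and it has no
ellipticity in the vertical direction $t$. Moreover, solutions need not be
convex in $t$, their sections need not be convex, and differentiating the
equation horizontally produces derivatives of $u_t$ with no sign.

Our proof rests on two observations. The first is that a screw motion about a
vertical axis preserves $\det\cH(u)$ and moves the points of a certain cylinder
horizontally. The maximum principle in this cylinder then bounds vertical
derivatives by horizontal ones, and yields that $u_t$ is bounded, Theorem
\ref{thm:vertical}. The second is that a solution is strictly convex along
every horizontal martingale, Theorem \ref{thm:strict}. Applied to segments,
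this allows us to normalize sections in the manner of Caffarelli \cite{C1,C2}
and gives H\"older continuity of $\nabla_Hu$, Theorem \ref{thm:C1}. Applied to
the diffusion generated by the linearized operator, and combined once more
with screw motions, it gives the second derivative estimate, Proposition
\ref{prop:C2}. We also obtain an estimate of Schauder type, Theorem
\ref{thm:schauder}, and a version of the theorem of J\"orgens \cite{Jo}: an
entire solution of $\det\cH(u)=1$ with $u_t$ bounded is a polynomial, and this
fails without the bound, Theorem \ref{thm:entire}. The use of controlled
martingales for Monge--Amp\`ere equations follows Krylov \cite{Kr}, and the
averaging of translates in Lemma \ref{lm:approx} is an idea of Bedford and
Taylor \cite{BT}. We do not use a Harnack inequality for subelliptic operators
with measurable coefficients.

The plan is the following. Section \ref{sec:prelim} collects notation and known
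facts. The bound for $u_t$ is in Section \ref{sec:vertical}, and strict
convexity is in Section \ref{sec:strict}. In Section \ref{sec:sections} we
normalize sections. Section \ref{sec:one} treats the equation with constant
right hand side. The general equation and entire solutions are considered in
Section \ref{sec:regularity}.

\section{Preliminaries and viscosity solutions}\label{sec:prelim}

We write $\xi=(z,t)$, $z=(x,y)$, and use the conventions of \cite{GM}:
\[
\xi_0\circ\xi=(z_0+z,\;t_0+t+2(xy_0-yx_0)),\qquad
X=\p_x+2y\p_t,\qquad Y=\p_y-2x\p_t .
\]
Thus $[X,Y]=-4\p_t$. With $\theta=dt+2(x\,dy-y\,dx)$, a vector $V\in\R^3$ based
at $\xi$ equals $V_1X+V_2Y+\theta(V)\p_t$, and it is horizontal if
$\theta(V)=0$. We set $\nabla_Hu=(Xu,Yu)$ and
\[
\cH(u)=\left[\begin{matrix}X^2u&(XYu+YXu)/2\\(XYu+YXu)/2&Y^2u\end{matrix}\right].
\]
This is the Euclidean Hessian $D^2u$ restricted to the horizontal plane, in
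the basis $X,Y$. In particular it vanishes on affine functions of $\xi$.

Let $\|\xi\|=\max\{|z|,|t|^{1/2}\}$. Then
$d(\xi,\xi_0)=\|\xi_0^{-1}\circ\xi\|$ is a distance, whose balls are denoted by
$Q_r(\xi_0)$. We write $B_r$ for Euclidean balls in $\R^3$ and $D_r$ for discs
in $\R^2$. The spaces $C^k$, $W^{k,p}$ and the words Lipschitz and semiconcave
have their Euclidean meaning. A function is in $\Gamma^{k,\alpha}$ if its
horizontal derivatives up to order $k$ are $\alpha$--H\"older continuous for
$d$. For $0<\alpha<1$ this holds locally as soon as there are expansions
\[
|u(\xi_0\circ\xi)-P_{\xi_0}(\xi)|\le C\|\xi\|^{k+\alpha},
\]
uniformly in $\xi_0$, with polynomials of degree at most $k$, the variable $t$
having degree two; see \cite{Kz}. The space $S^{2,p}$ consists of the functions
whose horizontal derivatives up to order two are in $L^p$. Locally it is
contained in $W^{1,p}$.

For a $2\times2$ matrix $A$ with $\det A>0$ and operator norm $|A|$, the map
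$\delta_A\xi=(Az,t\det A)$ is an automorphism, and
$\|\delta_A\xi\|\le|A|\,\|\xi\|$. We call
\begin{equation}\label{rescale}
\tilde u(\xi)=\frac{u(\xi_0\circ\delta_A\xi)-l(z)}{\det A},\qquad l\text{ affine},
\end{equation}
a \emph{rescaling} of $u$. At corresponding points
\[
\cH(\tilde u)=\frac{A^T\cH(u)A}{\det A},\qquad
\det\cH(\tilde u)=\det\cH(u),\qquad \tilde u_t=u_t .
\]
For $V\in\R^3$ let
$\widetilde V=V_1(\p_x-2y\p_t)+V_2(\p_y+2x\p_t)+V_3\p_t$. This field commutes
with $X$ and $Y$, and its flow is $(hV)\circ\xi=\xi+h\widetilde V(\xi)$.

\subsection{Viscosity solutions}
A continuous function is $\cH$--convex if it is convex on every horizontal
segment in its domain.

\begin{definition}
An $\cH$--convex function $u$ is a subsolution of \eqref{MA} if
$\det\cH(\varphi)\ge F(\xi,u,\nabla_H\varphi)$ at each point where a $C^2$
function $\varphi$ touches $u$ from above. It is a supersolution if the opposite
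inequality holds at each point where $\varphi$ touches $u$ from below and
$\cH(\varphi)>0$. It is a solution if it is both.
\end{definition}

For a symmetric matrix $P$ and $g\ge0$ put
\[
\cF(P,g)=\min\{\trace(aP)-2g\sqrt{\det a}\;:\;a\ge0,\ \trace a=1\}.
\]
Then $\cF(P,g)\ge0$ exactly when $P\ge0$ and $\det P\ge g^2$, and
\begin{equation}\label{Fprop}
\cF(P+cI,g)=\cF(P,g)+c,\qquad |\cF(P,g)-\cF(P,g')|\le|g-g'| .
\end{equation}
So \eqref{MA} is the equation $\cF(\cH(u),\sqrt F)=0$ in the sense of
\cite{CIL}, and solutions are stable under locally uniform limits. We shall use
the following known facts.

\begin{enumerate}
\item[(P1)] Let $\Omega$ be bounded and let $g(\xi,q)\ge0$ be bounded and
uniformly continuous. Suppose $u,v\in C(\bar\Omega)$ satisfy
\[
\cF(\cH(v),g(\xi,\nabla_Hv))\ge\e>0,\qquad \cF(\cH(u),g(\xi,\nabla_Hu))\le0
\]
in the viscosity sense. If $v\le u$ on $\p\Omega$, then $v\le u$ in $\Omega$
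\cite[Example 3.6 and Section 5.C]{CIL}. When $g$ does not depend on $q$ one may
take $\e=0$, by adding to $v$ a small multiple of $|z|^2$.

\item[(P2)] For a constant $g\ge0$, a continuous $u$ satisfies
$\cF(\cH(u),g)\ge0$ in the viscosity sense if and only if
$\trace(a\cH(u))\ge2g\sqrt{\det a}$ in distributions for every constant $a\ge0$
\cite{Is}. Hence this inequality is preserved by convex combinations and by the
mollification $\int u(\eta\circ\xi)\phi(\eta)\,d\eta$, and it implies
$\cH$--convexity.

\item[(P3)] If $u$ is $\cH$--convex and $|u|\le K$ in $Q_1$, then in $Q_r$,
$r<1$, it is Lipschitz for $d$ with constant $C_rK$ \cite{LMS,GM}. By
mollification, at each $\xi_0$ it has a \emph{support}: an affine $l(z)$ with
$l(0)=u(\xi_0)$ and $l(z)\le u(\xi_0\circ(z,0))$.

\item[(P4)] Let $\Omega$ be bounded, and suppose some $\varrho\in C^2(\bar\Omega)$
vanishes on $\p\Omega$ and has $\cH(\varrho)\ge I$. Euclidean balls are
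examples. For $0<f\in C(\bar\Omega)$, the equation $\det\cH(u)=f$ has a unique
solution with given continuous boundary values. This follows by Perron's method;
see \cite{BM}.
\end{enumerate}

\subsection{Linear estimates}
Let $a$ be a bounded, uniformly positive definite symmetric matrix with entries
in $VMO$ for the distance $d$, and let $b$ be bounded. By the theorem of
Bramanti and Brandolini \cite{BB}, with the first order term absorbed by
interpolation,
\begin{equation}\label{Lp}
\|w\|_{S^{2,p}(\Omega')}\le
C\left(\|\trace(a\cH(w))+b\cdot\nabla_Hw\|_{L^p(\Omega)}+\|w\|_{L^p(\Omega)}\right)
\end{equation}
for $w\in S^{2,p}(\Omega)$, $1<p<\infty$ and $\Omega'\Subset\Omega$. The
constant depends on $a,b$ only through their bounds and the $VMO$ modulus of
$a$.

\begin{lemma}\label{lm:bootstrap}
Let $F$ be smooth and positive. Suppose $u\in S^{2,\infty}_{loc}$ satisfies
\eqref{MA} and $\cH(u)>0$ a.e., and $\cH(u)\in VMO_{loc}$. Then $u$ is smooth,
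and its derivatives are bounded locally in terms of $F$, the $S^{2,\infty}$ norm
of $u$ and the $VMO$ modulus of $\cH(u)$.
\end{lemma}

\begin{proof}
We prove by induction on $k$ that every $w=\widetilde V_1\cdots\widetilde V_ku$
is in $S^{2,p}_{loc}$ for all $p<\infty$. Write $u^h(\xi)=u((hV)\circ\xi)$. For
$2\times2$ symmetric matrices
\begin{equation}\label{cof}
\det P-\det P'=\tfrac12\trace\left(\cof(P+P')(P-P')\right).
\end{equation}
Hence the bounded function $(u^h-u)/h$ solves a linear equation with
$a=\frac12\cof(\cH(u^h)+\cH(u))$, and with $b$ and right hand side bounded
uniformly in $h$. Left translations do not change the $VMO$ modulus, so
\eqref{Lp} gives the case $k=1$. If the claim holds up to $k$, differentiating
\eqref{MA} $k$ times gives $\trace(a\cH(w))+b\cdot\nabla_Hw=G$, where
$a=\cof\cH(u)$, $b$ is locally bounded, and $a,b,G\in W^{1,p}_{loc}$ for all
$p<\infty$. Applying \eqref{Lp} to $(w^h-w)/h$ gives the case $k+1$.
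\end{proof}

\section{Estimate of the vertical derivative}\label{sec:vertical}

Convexity alone makes $u$ H\"older continuous of order $1/2$ in $t$. The
equation improves this as follows.

\begin{theorem}\label{thm:vertical}
Let $F$ be positive and locally Lipschitz, and let $u$ be a solution of
\eqref{MA} in $Q_1$ with $|u|\le K$. Then $u$ is Lipschitz in $Q_{1/2}$ and
$|u_t|\le C(K,F)$ there.
\end{theorem}

\begin{proof}
By (P3), test functions touching $u$ in $Q_{3/4}$ have horizontal gradient at
most $CK$ at the point of contact. We may therefore assume that $g=\sqrt F$ is
bounded and globally Lipschitz. Fix $h_0>0$ and let
\[
\omega(\rho)=\sup\{|u(z,t)-u(z,t')|:(z,t),(z,t')\in Q_\rho,\ |t-t'|\le h_0\}.
\]
We claim that there are $C$ and $\delta_0\le1/16$, depending on $K$ and $F$,
with
\begin{equation}\label{omega}
\omega(\rho)\le\tfrac1{32}\,\omega(\rho+2\delta)+Ch_0/\delta
\qquad\text{if }\delta\le\delta_0,\ \rho+2\delta\le3/4 .
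\end{equation}
Iterating with $\delta=2^{-k}\delta_0$ then gives $\omega(1/2)\le Ch_0$, which
together with (P3) proves the theorem.

Take two points as in the definition of $\omega(\rho)$. After a left translation
they are $0$ and $(0,h)$. If $|h|\ge\delta^2$, then (P3) gives
$|u(0,h)-u(0)|\le C|h|^{1/2}\le C|h|/\delta$. Suppose $0<|h|<\delta^2$, put
$r=\delta/4$, and, regarding $z$ as a complex number, let
\[
\Omega=D_r\times(-\delta^2,\delta^2),\qquad
\Phi(z,t)=\left(e^{-ih/(2r^2)}z,\;t+h\right).
\]
The arc $s\mapsto(e^{-is/(2r^2)}z,\,t+s|z|^2/r^2)$ is horizontal. So for
$\xi\in\bar\Omega$ one goes from $\xi$ to $\Phi(\xi)$, within $Q_{2\delta}$, by
a horizontal arc of length at most $2|h|/\delta$ followed by a vertical segment
of length $(1-|z|^2/r^2)|h|$. Consequently, for some $C_0\ge1$,
\[
|u\circ\Phi-u|\le\mu:=\omega(\rho+2\delta)+C_0|h|/\delta\quad\text{in }\bar\Omega,
\]
and $|u\circ\Phi-u|\le C_0|h|/\delta$ where $|z|=r$. Let
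\[
b=\mu\,\delta^{-4}\left(8r^2(|z|^2-r^2)-t^2\right),\qquad
v=u\circ\Phi+b-C_0|h|/\delta .
\]
Then $v\le u$ on $\p\Omega$. Since $\cH(t^2)\le8|z|^2I$, we have
$\cH(b)\ge\frac12\mu\delta^{-2}I$ and $|\nabla_Hb|\le2\mu/\delta$ in $\Omega$.
The map $\Phi$ rotates horizontal gradients and Hessians by the angle
$8|h|/\delta^2\le8\mu/\delta$, and $\cF$ is invariant under rotations. It follows
from \eqref{Fprop} that, in the viscosity sense,
\[
\cF\left(\cH(v),g(\xi,u(\xi),\nabla_Hv)\right)\ge
\frac{\mu}{2\delta^2}-\frac{C\mu}{\delta}>0
\]
if $\delta_0$ is small. By (P1), $v(0)\le u(0)$, that is,
$u(0,h)-u(0)\le\mu/32+C_0|h|/\delta$. Interchanging the two points we get
\eqref{omega}.
\end{proof}

\section{Strict convexity}\label{sec:strict}

Fix $M\ge1$; from now on constants may depend on $M$. We consider
$\cH$--convex functions such that
\begin{equation}\label{class}
M^{-2}\le\det\cH(u)\le M^2,\qquad |u_t|\le M,
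\end{equation}
the first two inequalities in the viscosity sense and the last in
distributions. These conditions are invariant under rescalings and under the
reflection $(x,y,t)\mapsto(x,-y,-t)$. Let $\cS(K)$ be the class of functions
satisfying \eqref{class} and $|u|\le K$ in $Q_1$. By (P3) they are uniformly
Lipschitz in $Q_{7/8}$.

\begin{remark}\rm
The measure $\mu(u)$ of \cite{GM} is a weak limit of
$\det\cH(u_k)+12(\p_tu_k)^2$, so it dominates $12u_t^2\,d\xi$. Thus $u_t$ is
bounded whenever $\mu(u)$ has bounded density, with no continuity required of
$\det\cH(u)$.
\end{remark}

A \emph{horizontal martingale} is a bounded process $\xi_s=(x_s,y_s,t_s)$ with a
deterministic starting point, such that $z_s=(x_s,y_s)$ is an It\^o integral
with respect to a Brownian motion and $dt=2(y\,dx-x\,dy)$. We denote quadratic
variation by $[\,\cdot\,]$. For smooth $u$, It\^o's formula reads
\begin{equation}\label{ito}
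d\,u(\xi_s)=\nabla_Hu\cdot dz+\tfrac12\trace\left(\cH(u)\,d[z]\right).
\end{equation}
By mollification, $u(\xi_s)$ is a submartingale for every $\cH$--convex $u$.

The next lemma perturbs a horizontal martingale so that the increase of $u$
along it is much larger than the mean size of the perturbation.

\begin{lemma}\label{lm:perturb}
Given $\e,N>0$ there is $\ell\geq 1$ with the following property. Let $\xi_s$ be a
horizontal martingale with $|x_s|\le1$ and $\E[x]_\infty\ge\e$. After adjoining
an independent Brownian motion, there are a process $\zeta_s=(0,m_s,q_s)$ with
$\zeta_0$ deterministic and a stopping time $\tau\le\infty$ such that
\[
m_s>0\ \text{ and }\ |\zeta_s|\le\ell\quad\text{for }s\le\tau,\qquad
|\zeta_0|+\E|\zeta_\tau|\le12,
\]
and
\begin{equation}\label{gain}
\E\,u(\xi_\tau+\delta\zeta_\tau)-u(\xi_0+\delta\zeta_0)\ge N\delta .
\end{equation}
Here $\delta>0$ is arbitrary, and $u$ is any subsolution of $\det\cH(u)=M^{-2}$
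near a compact set containing the paths $\xi_s+\delta\zeta_s$, $s\le\tau$.
\end{lemma}

\begin{proof}
Since $|x_s|\le1$, the conditional mean of the increase of $[x]$ after any
stopping time is at most $1$. Hence $\E([x]_\infty-T)_+\le1/T$. We take $T=2/\e$
and stop everything when $[x]$ reaches $T$. So we may assume
\[
[x]_\infty\le T,\qquad \e/2\le\E[x]_\infty\le1 .
\]
Let $W$ be an independent Brownian motion and $d\beta=(d[x]/ds)^{1/2}dW$. For
$\eta>0$ the function $\sigma(m,n)=m^2(n^2+\eta^2m^2)^{-1/2}$ is Lipschitz, so
we can solve
\[
dm=\sigma(m,n)\,d\beta,\qquad dn=m\,dx,\qquad m_0=1,\quad n_0=0 .
\]
As $\sigma\le|m|/\eta$, the process $m$ is the stochastic exponential of a
martingale with quadratic variation at most $T/\eta^2$. Thus $m>0$ and
$\E\sup_s(m_s^2+n_s^2)\le C(\eta,\e)$. Also $m_s$ has conditional mean $1$ given
the whole original filtration, and therefore
\begin{equation}\label{meanm}
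\E\int_0^\infty m\,d[x]=\E[x]_\infty .
\end{equation}
Put $q=4n-2xm$. Then $dq=2(m\,dx-x\,dm)$, so $\xi+\delta\zeta$ satisfies the
horizontality relation. The quadratic variation of its first two components
is $d[z]+\delta^2\sigma^2\,e_2\otimes e_2\,d[x]$, and the density of this matrix
has determinant at least $(\delta\sigma\,d[x]/ds)^2$. Let $\tau$ be the first
time at which $3m+4|n|$, an upper bound for $|\zeta|$, reaches $\ell>3$. By
\eqref{ito}, the inequality $\trace(PP')\ge2\sqrt{\det P\det P'}$ and
mollification, the left hand side of \eqref{gain} is at least
\begin{equation}\label{gain2}
\frac{\delta}{M}\,\E\int_0^\tau\sigma\,d[x].
\end{equation}

Let $\Theta$ be smooth, even and convex, with $\Theta(0)=0$. The drift of
$m\Theta(n/m)$ is
\[
\frac{\Theta''(n/m)}{2m}\left(m^2+\frac{n^2}{m^2}\sigma^2\right)d[x]
\le m\,\Theta''(n/m)\,d[x].
\]
By localization and Fatou's lemma, for every stopping time $\tau'\leq\infty$,
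\begin{equation}\label{Theta}
\E\,m_{\tau'}\Theta(n_{\tau'}/m_{\tau'})\le\E\int_0^\infty m\,\Theta''(n/m)\,d[x].
\end{equation}
With $\Theta(r)=r^2$ and \eqref{meanm} we get $\E(n_\tau^2/m_\tau)\le2$. Since
$\E m_\tau=1$, it follows that $\E|n_\tau|\le\sqrt2$, and so
$|\zeta_0|+\E|\zeta_\tau|\le6+4\sqrt2\le12$.

Next take $\Theta''(r)=(r^2+\eta^2)^{-1/2}$, so that $m\Theta''(n/m)=\sigma$. By
\eqref{meanm},
\[
\E|n_\infty|\ge\E(n_\infty x_\infty)=\E\int_0^\infty m\,d[x]\ge\e/2 .
\]
Convexity gives $\Theta(r)\ge\Theta'(\e/4)(|r|-\e/4)$, and \eqref{Theta} yields
\[
\E\int_0^\infty\sigma\,d[x]\ge\frac\e4\,\Theta'(\e/4)
=\frac\e4\,\sinh^{-1}\frac{\e}{4\eta}.
\]
Choose $\eta$ so that this exceeds $MN+1$. Finally,
\[
\E\int_\tau^\infty\sigma\,d[x]\le
\frac{T}{\eta\,\ell}\,\E\sup_s(3m_s+4|n_s|)^2\le1
\]
for $\ell$ large, and \eqref{gain} follows from \eqref{gain2}.
\end{proof}

\begin{theorem}\label{thm:strict}
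Given $\e,K>0$ there is $\gamma>0$ such that
\[
\E\,u(\xi_\infty)\ge u(\xi_0)+\gamma
\]
for every $u\in\cS(K)$ and every horizontal martingale in $\bar Q_{3/4}$ with
$\E|z_\infty-z_0|^2\ge\e$. In particular, if $\xi_\pm\in\bar Q_{3/4}$ are the ends
of a horizontal segment with midpoint $\xi_0$ and $|z_+-z_0|^2\ge\e$, then
\begin{equation}\label{segment}
u(\xi_+)+u(\xi_-)-2u(\xi_0)\ge2\gamma .
\end{equation}
\end{theorem}

\begin{proof}
After a rotation, $\E[x]_\infty\ge\e/2$. Let $C=C(K)$ be a Lipschitz constant for
$u$ in $Q_{7/8}$, and apply Lemma \ref{lm:perturb} with $\e/2$ and $N=12C+1$. For
$\delta=1/(10\ell)$ the perturbed paths stay in a compact subset of $Q_{7/8}$, and
\[
\E\,u(\xi_\infty)-u(\xi_0)\ge\E\,u(\xi_\tau)-u(\xi_0)\ge N\delta-12C\delta=\delta .
\]
To get \eqref{segment}, take a Brownian motion on the segment, stopped at its
ends.
\end{proof}

\section{Normalization of sections}\label{sec:sections}

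The function $u(z,0)$ is convex on lines through the origin, but in general not
on other lines. We therefore work with the convex hulls of its sublevel sets.

\begin{lemma}\label{lm:section}
There are $c,K_0>0$, depending only on $M$, with the following property. Let $u$
satisfy \eqref{class} near $\bar D_\rho\times[-50\rho^2,50\rho^2]$. Suppose that
$u(0)=0$, $u(z,0)\ge0$ in $D_\rho$, and $u(z,0)>h>0$ for $|z|=\rho$. Then there
is a matrix $A$ such that
\[
|A|\le\rho,\qquad\det A\ge ch,\qquad\frac{u\circ\delta_A}{\det A}\in\cS(K_0).
\]
\end{lemma}

\begin{proof}
Let $S=\{z\in\bar D_\rho:u(z,0)\le h\}$ and let $\hat S$ be its convex hull. Then
$u(z,0)\ge h$ on $\p\hat S$. By John's lemma there is $A_0$, with
$0<\det A_0\le\rho^2$, such that $A_0^{-1}\hat S$ lies between concentric discs of
radii $1$ and $2$. We replace $u$ by $u\circ\delta_{A_0}/\det A_0$ and $h$ by
$h/\det A_0$, and so assume
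\[
\bar D_1(z_0)\subset\hat S\subset\bar D_2(z_0)\subset\bar D_4 .
\]
Now \eqref{class} holds near the prism $\Pi=\hat S\times[-50,50]$. We have
$u\ge-M|t|$ in $\Pi$, and $u\ge h-M|t|$ on its lateral boundary.

If $z',z''\in\hat S$, the horizontal segment over $[z',z'']$ that starts at
$(z',0)$ ends at a height of modulus at most $32$. Convexity on this segment and
$|u_t|\le M$ give, for $0\le s\le1$,
\begin{equation}\label{almost}
u((1-s)z'+sz'',0)\le(1-s)u(z',0)+s\,u(z'',0)+64Ms .
\end{equation}
Using this twice we get $u(z,0)\le h+128M$ in $\hat S$.

{\bf Step 1.} $h\le2000M$.

Let $\kappa=M+h/2500$ and $b=h+\kappa\left(65(|z|^2-16)-t^2-1\right)$. Then
$\cH(b)\ge2\kappa I$ in $\Pi$ and $b\le u$ on $\p\Pi$. Since $\det\cH(b)>M^2$, the
function $u-b$ has no interior minimum. Hence $0\ge b(0)=h-1041\kappa$, which gives
the claim.

{\bf Step 2.} $h\ge c_1$, with $c_1>0$ depending only on $M$.

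Since $\hat S$ contains a closed unit disc, $S$ contains a point $z_1$ with
$|z_1|\ge1$. After a rotation $z_1$ is on the positive $x$--axis, and then
$u(x,0,0)\le h$ for $0\le x\le1$. For the same reason $S$ contains a point $z_2$
with $|y_2|\ge1$, and after a reflection $y_2\ge1$. By \eqref{almost},
\[
-M|t|\le u\le h+64My+M|t|
\]
in the part of $\Pi$ over the triangle with vertices $0$, $(1,0)$, $z_2$. This
triangle contains $[1/4,3/4]\times[0,1/20]$. Apply Lemma \ref{lm:perturb}, with
$\e=1/16$ and $N=780M+1$, to a Brownian motion on the $x$--axis started at $1/2$
and stopped at $1/4$ and $3/4$. Take $\delta=1/(20\ell)$. Because $m_s>0$, the
perturbed paths lie over the triangle. So \eqref{gain} gives
$N\delta\le h+12\cdot65M\delta$, that is, $h\ge\delta$.

{\bf Step 3.} The distance $r$ from $0$ to $\p\hat S$ is bounded below.

Rotate so that $\hat S\subset\{y\ge-r\}$. Let $\psi=16y^2(x^2+121)$. For
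$v\in\R^2$ and $|z|\le4$,
\[
\langle\cH(\psi)v,v\rangle\ge16y^2v_1^2+16(242-14x^2)v_2^2,\qquad
\langle\cH(t^2)v,v\rangle\le16y^2v_1^2+16x^2v_2^2,
\]
and so $\langle\cH(\psi-t^2)v,v\rangle\ge32v_2^2$. In $\hat S$ we have
$\psi\le C_1|y|\le C_1(y+2r)$ with an absolute constant $C_1$. For $\kappa\ge h$ let
\[
b=h+\kappa\left(\psi-C_1(y+2r)-t^2\right)+\frac{M^2}{\kappa}(|z|^2-17).
\]
In $\Pi$ we have $\cH(b)>0$, $\det\cH(b)\ge64M^2$ and
$b\le h-\kappa t^2/2-M|t|$. Thus $b\le u$ on $\p\Pi$, and as in Step 1
\[
0\ge b(0)=h-2C_1\kappa r-17M^2/\kappa .
\]
By Steps 1 and 2 we can fix $\kappa\ge h$, depending only on $M$, with
$17M^2/\kappa\le h/2$. Then $r\ge c_1/(4C_1\kappa)$.

The lemma follows with $A=rA_0$.
\end{proof}

\begin{proposition}\label{prop:renorm}
Let $u\in\cS(K)$, $\xi_0\in\bar Q_{1/2}$, and let $l$ be a support of $u$ at
$\xi_0$. There is a matrix $A$ with $|A|\le1/20$ and $|A^{-1}|\le C(K)$ for which
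the rescaling \eqref{rescale} belongs to $\cS(K_0)$. The constant $K_0$ does not
depend on $K$.
\end{proposition}

\begin{proof}
Let $v(\xi)=u(\xi_0\circ\xi)-l(z)$. For $|z|=1/20$, \eqref{segment} gives
$v(z,0)\ge2v(z/2,0)+2\gamma\ge2\gamma$, with $\gamma=\gamma(K)$. Apply Lemma
\ref{lm:section} with $\rho=1/20$ and $h=\gamma$, and note that
$|A^{-1}|=|A|/\det A$.
\end{proof}

\begin{theorem}\label{thm:C1}
There is $\alpha=\alpha(M)\in(0,1)$ such that every $u\in\cS(K)$ belongs to
$\Gamma^{1,\alpha}(Q_{1/4})$, with norm at most $C(K)$.
\end{theorem}

\begin{proof}
Let $\xi_0$ and $v$ be as above. Apply Proposition \ref{prop:renorm} at $\xi_0$,
and then repeatedly at the origin with the support $0$. Let $A_k$ be the product
of the first $k$ matrices, and $a_k\ge b_k$ its singular values. Then
$a_k\le20^{-k}$, $b_1\ge c(K)$, and $b_{k+1}\ge c\,b_k$ with $c=c(M)$. Hence
$a_k\le C(K)b_k^\alpha$ for some $\alpha=\alpha(M)\in(0,1)$. If
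$b_{k+1}\le|z|<b_k$, then
\[
0\le v(z,0)\le K_0\,a_kb_k\le C|z|^{1+\alpha}.
\]
Since $|v_t|\le M$, we get $|v(\xi)|\le C\|\xi\|^{1+\alpha}$, uniformly in $\xi_0$.
\end{proof}

\section{Constant right hand side}\label{sec:one}

In this section we consider
\begin{equation}\label{one}
\det\cH(u)=1 .
\end{equation}
We first bound $D^2u$ from above for smooth solutions. We then show that
semiconcave solutions are smooth and that they approximate every solution.

\subsection{Second derivative estimate}
Let $\lambda(u,\xi)$ be the largest eigenvalue of the Euclidean Hessian
$D^2u(\xi)$. It is positive for solutions of \eqref{one}.

\begin{lemma}\label{lm:decay}
If $u\in\cS(K)$ is a smooth solution of \eqref{one}, then for every $\e>0$
\[
\lambda(u,0)\le\e\sup_{Q_{1/2}}\lambda(u,\cdot)+C(\e,K).
\]
\end{lemma}

\begin{proof}
Call the supremum $\Lambda$, and set $a=\cH(u)^{-1}$ and $Lw=\trace(a\cH(w))$.
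Then $Lu=2$ and $\trace a=\trace\cH(u)$. Let $R=x\p_y-y\p_x$. The flow of a field
$Z=\widetilde V+\kappa R$, $\kappa\in\R$, consists of left translations composed
with rotations, and so it preserves \eqref{one}. Differentiating
$\log\det\cH(u)=0$ along the flow we get
\begin{equation}\label{jacobi}
L(Zu)=0,\qquad L(Z^2u)=\trace\left((a\,\cH(Zu))^2\right)\ge0 .
\end{equation}
The diffusion $\xi_s$ generated by $L$ is given by $dz=\sqrt{2a}\,dW$,
$dt=2(y\,dx-x\,dy)$. Stopped on leaving a compact subset of $Q_1$, it is a horizontal
martingale, and the exit time is finite because $L|z|^2\ge4$. If $\xi_0=0$ and
$|z_s|\le r$ up to such a stopping time $\tau$, then
\begin{equation}\label{tmoment}
\E\,t_\tau^2\le4r^2\,\E|z_\tau|^2 .
\end{equation}

{\bf Step 1.} Horizontal directions. We show that for every $\delta>0$
\begin{equation}\label{horizontal}
\sup_{\bar Q_{1/4}}|\cH(u)|\le C\delta\Lambda+C(\delta,K),
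\end{equation}
the first constant being absolute.

Move a given point of $\bar Q_{1/4}$ to the origin by a left translation. Then
$D^2u\le C\Lambda I$ in $\bar Q_{1/4}$. Start the diffusion at $0$ and let $\tau$ be
its exit time from $Q_{1/4}$. Since $\E\,u(\xi_{s\wedge\tau})-u(0)\le2s$, Theorem
\ref{thm:strict} provides $s_0=s_0(\delta,K)>0$ such that
$\E|z_{s\wedge\tau}|^2\le\delta$ for $s\le s_0$. By \eqref{tmoment} and
Chebyshev's inequality, the event $\tau\le s_0$ has probability at most $C\delta$.

Let $V=(v,0)$ with $|v|=1$, and $w=\widetilde V^2u=D^2u(\widetilde V,\widetilde V)$.
With $\vartheta=\theta(\widetilde V)$ we have $|\vartheta|\le4|z|\le1$ and
\[
w=\langle\cH(u)v,v\rangle+2\vartheta\,v\cdot\nabla_Hu_t+\vartheta^2u_{tt}
\le G+C\Lambda|z|^2 ,
\]
where, by the Cauchy--Schwarz inequality and $Lu_t=0$, we may take
\[
G=2\trace\cH(u)+\langle a\nabla_Hu_t,\nabla_Hu_t\rangle
=L\left(|z|^2+\tfrac12u_t^2\right).
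\]
In particular $\E\int_0^\tau G(\xi_s)\,ds\le1+M^2$. Since $Lw\ge0$ and
$w\le C\Lambda$, for $s\le s_0$ we have
\[
w(0)\le\E\,w(\xi_{s\wedge\tau})\le
\E\left(G(\xi_s)\mathbf 1_{\{s<\tau\}}\right)+C\delta\Lambda .
\]
Averaging over $0\le s\le s_0$ gives $w(0)\le(1+M^2)/s_0+C\delta\Lambda$, which is
\eqref{horizontal}.

{\bf Step 2.} Arbitrary directions.

Let $V\in\R^3$ be a unit vector with $V_3>0$. For $0<r\le1/8$ take
$Z=\widetilde V-R/(2r^2)$. Then $Z(0)=V$ and
\[
\theta(Z)=V_3+4(xV_2-yV_1)-|z|^2/r^2 .
\]
The set $\Delta=\{z:\theta(Z)>0\}$ is a disc with $0\in\Delta\subset D_{2r}$. In
the cylinder $\Delta\times(-1/16,1/16)$ we have
\[
|Z|\le C/r,\qquad|Z^2u-D^2u(Z,Z)|\le C(r,K).
\]
On the lateral boundary $Z$ is horizontal, so there $D^2u(Z,Z)$ is at most
$Cr^{-2}$ times the left hand side of \eqref{horizontal}. On the two bases
$D^2u(Z,Z)\le Cr^{-2}\Lambda$. By \eqref{tmoment}, the diffusion started at $0$
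leaves through the bases with probability at most $Cr^4$. Hence \eqref{jacobi}
gives
\[
D^2u(0)(V,V)\le C(\delta r^{-2}+r^2)\Lambda+C(r,\delta,K).
\]
By evenness and continuity this holds for all unit $V$. It remains to choose $r$
and then $\delta$.
\end{proof}

\begin{proposition}\label{prop:C2}
If $u\in\cS(K)$ solves \eqref{one} and is smooth near $\bar Q_1$, then
$D^2u\le C(K)I$ in $Q_{1/2}$.
\end{proposition}

\begin{proof}
Let $\mathcal R$ be the set of all rescalings \eqref{rescale} of $u$ that belong
to $\cS(K_0)$ and satisfy $\xi_0\circ\delta_A\bar Q_1\subset\bar Q_1$. Put
$\Lambda=\sup\{\lambda(v,0):v\in\mathcal R\}$.

This number is finite. Indeed, $\cH(u)\ge\mu I$ in $\bar Q_1$ for some $\mu>0$
depending on $u$. Taking second differences of $v\in\mathcal R$ on horizontal lines
through $0$, we find $\mu|A|^2/\det A\le4K_0$. Also $|A|\le1$, and so
$\lambda(v,0)\le C\|D^2u\|_\infty|A|^2/\det A$ is bounded on $\mathcal R$.

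Let $v\in\mathcal R$ and $\xi_1\in Q_{1/2}$. Proposition \ref{prop:renorm},
applied to $v$ at $\xi_1$, produces another element of $\mathcal R$, by an affine
change of variables whose inverse is bounded in terms of $M$. Therefore
$\lambda(v,\xi_1)\le C_1\Lambda$ with $C_1=C_1(M)$. Lemma \ref{lm:decay} with
$\e=1/(2C_1)$ gives $\lambda(v,0)\le\Lambda/2+C(M)$, and so $\Lambda\le2C(M)$. A
last application of Proposition \ref{prop:renorm}, to $u$ itself, gives
$\lambda(u,\cdot)\le C(K)\Lambda$ in $Q_{1/2}$.
\end{proof}

\subsection{Semiconcave solutions}
Suppose $u$ is a solution of \eqref{one} with $\cH(u)\le NI$ and $|u_t|\le N$ in
distributions. By (P2), $\cH(u)$ is a bounded function with $\det\cH(u)\ge1$ and
$\cH(u)\ge N^{-1}I$ a.e. Since $[X,Y]=-4\p_t$, all horizontal second derivatives
are bounded, and $\nabla_Hu$ is Lipschitz for $d$.

\begin{lemma}\label{lm:liouville}
Let $u$ be a solution of \eqref{one} in $\Hs^1$ with $\cH(u)\le NI$ and
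$|u_t|\le N$. If $u$ is concave in $t$, then $u=P(z)+ct$ with $P$ a quadratic
polynomial.
\end{lemma}

\begin{proof}
We have $|u(z,t)-u(0,t)|\le C|z|(1+\|(z,t)\|)$. So the limits
$c_\pm=\lim_{t\to\pm\infty}u(z,t)/t$ do not depend on $z$, and
$c_+\le u_t\le c_-$. Suppose $c_+<c_-$. Along a sequence $\rho\to\infty$, the
functions $\rho^{-2}u(\rho z,\rho^2t)$ converge locally uniformly to a solution
$U$ with the same bounds, and $U(0,t)=c_\pm t$ for $\pm t\ge0$. The solution
$U_1(z,t)=U(z,t+1)-c_+$ satisfies $U_1\ge U$ and $U_1(0)=U(0)$, while $U_1>U$ on
$\bar D_r\times\{-1\}$ for some $r>0$.

For $|z|<r$ let
\[
b=\exp\left(\phi(|z|^2)-\mu t\right),\qquad
\phi(s)=\frac{2s}{r^4}-\frac1{r^2-s}.
\]
Then
\[
\frac{\cH(b)}b=\left(2\phi'I+4\phi''z\otimes z\right)+\nu\otimes\nu,\qquad
|\nu|^2=4|z|^2(\phi'^2+\mu^2),
\]
where $\nu=\nabla_H\log b$. The matrix in parentheses is positive definite near
$z=0$. Away from $z=0$ its norm is an arbitrarily small fraction of $|\nu|^2$ if
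$\mu$ is large, because $|\phi'|+|\phi''|=o(\phi'^2)$ as $s\to r^2$. So we can fix
$\mu$ with $\trace(a\cH(b))\ge c|\cH(b)|$ whenever $N^{-1}I\le a\le NI$. Choose
$T>0$ such that $b\le b(0)/2$ for $t=T$.

For small $\e>0$ the function $v=U+\e(b-b(0)/2)$ has $\cH(v)>0$ and
$\det\cH(v)\ge1$ a.e. in $D_r\times(-1,T)$, and $v\le U_1$ on the boundary of this
cylinder. By (P2) and (P1), $v(0)\le U_1(0)$, a contradiction. Hence $c_+=c_-=c$ and
$u=P(z)+ct$, where $P$ is a convex solution of $\det D^2P=1$ in the plane. It is
quadratic by J\"orgens' theorem \cite{Jo}; see \cite[Chapter 4]{Gu}.
\end{proof}

\begin{proposition}\label{prop:semiconcave}
Let $u$ be a solution of \eqref{one} in $\Omega$ with $|u|\le K$ and $D^2u\le KI$
in distributions. Then $u$ is smooth, and
$\|u\|_{C^k(\Omega')}\le C(k,K,\Omega',\Omega)$ for $\Omega'\Subset\Omega$.
\end{proposition}

\begin{proof}
Locally $u$ is Lipschitz and $\cH(u)$ is bounded above, so $u\in S^{2,\infty}_{loc}$.
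Being semiconcave, $u$ is twice differentiable a.e., and \eqref{one} holds a.e. By
Lemma \ref{lm:bootstrap} it suffices to show that $\cH(u)$ has a local $VMO$ modulus
independent of $u$.

If this fails, there are such solutions $u_j$, points $\xi_j$ in a compact subset
of $\Omega$ and radii $r_j\to0$ such that the mean oscillation of $\cH(u_j)$ on
$Q_{r_j}(\xi_j)$ is bounded below. Let $v_j$ be the rescaling of $u_j$ at $\xi_j$
with $A=r_jI$, normalized by $v_j(0)=0$ and $\nabla_Hv_j(0)=0$. Then
$\p_{tt}v_j\le Kr_j^2$, and a subsequence converges locally uniformly to a function
as in Lemma \ref{lm:liouville}. Thus $\cH(v_j)$ converges weakly in $L^2(Q_1)$ to a
constant matrix $P>0$ with $\det P=1$. By strict concavity,
\[
0=\log\det\cH(v_j)\le\trace\left(P^{-1}(\cH(v_j)-P)\right)-c\,|\cH(v_j)-P|^2 .
\]
Integrating over $Q_1$ we see that the convergence is strong, a contradiction.
\end{proof}

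\begin{lemma}\label{lm:approx}
If $u$ solves \eqref{one} near a closed Euclidean ball $\bar B_{3r}$, then in the
concentric ball $B_r$ it is a uniform limit of semiconcave solutions.
\end{lemma}

\begin{proof}
Let $\xi_0$ be the center and $\psi=N(|\xi-\xi_0|^2-5r^2)$. For $N$ large, $\psi$
is a subsolution in $\R^3$, $\psi<u$ in $\bar B_{2r}$, and $\psi>u$ near
$\p B_{3r}$. So $\underline u=\max\{u,\psi\}$, extended by $\psi$, is a subsolution
in $\R^3$. Given $\e>0$, choose a smooth $\varphi\ge\underline u$ with
\[
\varphi=\psi\ \text{ outside }B_{3r},\qquad
\varphi\le u+\e\ \text{ on }\p B_{2r},\qquad
\varphi>u+\e\ \text{ in }\bar B_r .
\]
Let $w$ be the supremum of all subsolutions in $\R^3$ lying between $\underline u$
and $\varphi$. By (P1), $u\le w\le u+\e$ in $B_{2r}$.

Let $w_1,w_2$ be two such subsolutions. If $V\in\R^3$ is small and $C=C(\varphi)$
is large, then by (P2)
\[
\bar w(\xi)=\tfrac12\left(w_1(\xi+\widetilde V(\xi))+w_2(\xi-\widetilde V(\xi))\right)-C|V|^2
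\]
is a subsolution below $\varphi$ in $B_{4r}$. So $\max\{\bar w,\underline u\}$,
extended by $\psi$, is at most $w$. Taking suprema,
\[
w(\xi+\widetilde V(\xi))+w(\xi-\widetilde V(\xi))-2w(\xi)\le2C|V|^2\quad\text{in }B_{4r}.
\]
The linear map $V\mapsto\widetilde V(\xi)$ has a locally bounded inverse, so $w$ is
locally semiconcave, and in particular continuous. Perron's argument
\cite[Section 4]{CIL} now shows that $w$ is a solution in $\{w<\varphi\}$, which
contains $\bar B_r$.
\end{proof}

\begin{theorem}\label{thm:one}
Every solution of \eqref{one} in an open set $\Omega$ is smooth. If $|u|\le K$ and
$\Omega'\Subset\Omega$, then $\|u\|_{C^k(\Omega')}\le C(k,K,\Omega',\Omega)$.
\end{theorem}

\begin{proof}
By Lemma \ref{lm:approx} and Proposition \ref{prop:semiconcave}, $u$ is locally a
uniform limit of smooth solutions $u_j$. Theorem \ref{thm:vertical} bounds $\p_tu_j$,
and then Proposition \ref{prop:C2} bounds $D^2u_j$ from above, in terms of $K$ and
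the distance to $\p\Omega$. The last bound passes to $u$, and we apply Proposition
\ref{prop:semiconcave} again.
\end{proof}

\section{Interior regularity}\label{sec:regularity}

\subsection{The general equation}
We pass from \eqref{one} to \eqref{MA} by Caffarelli's perturbation method \cite{C2}.

\begin{theorem}\label{thm:schauder}
Let $u\in\cS(K)$ be a solution of $\det\cH(u)=f$, where $M^{-2}\le f\le M^2$ and
$f\in\Gamma^{0,\beta}(Q_1)$, $0<\beta<1$. Then $u\in\Gamma^{2,\beta}(Q_{1/4})$, with
norm bounded in terms of $K$, $M$, $\beta$ and $\|f\|_{\Gamma^{0,\beta}}$.
\end{theorem}

\begin{proof}
Call a polynomial admissible if it solves \eqref{one} and is the sum of an affine
function of $\xi$ and a quadratic form in $z$. The Taylor polynomial at $0$, of
homogeneous degree two, of a solution of \eqref{one} is admissible.

Let $w$ solve $\det\cH(w)=f$ in $Q_1$ with $|\sqrt f-1|\le\e<1$. Its
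\emph{replacement} is the solution $v$ of \eqref{one} in $B_{1/2}$ that equals $w$ on
the boundary, see (P4). Comparing $w$ with $v\pm\e(|z|^2-1)/2$ gives $|w-v|\le\e$.

We claim that, given $N$, there are $r\in(0,1/4)$ and $C_N$ with this property. If
$P$ is admissible, $|\cH(P)|\le2N$, and
\[
|w-P|\le\eta\le1,\qquad|\sqrt f-1|\le r^3\eta\qquad\text{in }Q_1,
\]
then $|w-P'|\le r^{2+\beta}\eta$ in $Q_r$ for an admissible $P'$ whose coefficients
differ from those of $P$ by at most $C_N\eta$. Indeed, after subtracting the affine
part of $P$, Theorem \ref{thm:one} bounds all interior derivatives of the replacement
$v$ in terms of $N$. By \eqref{cof}, $\trace(a\cH(v-P))=0$ with $a$ smooth and
uniformly positive. Applying \eqref{Lp} to this equation and to its derivatives along
the fields $\widetilde V$, we get $\|v-P\|_{C^3(Q_{1/4})}\le C\eta$. So the Taylor
polynomial $P'$ of $v$ satisfies $|w-P'|\le Cr^3\eta$ in $Q_r$, and the claim follows
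for small $r$.

Now fix $\xi_0\in Q_{1/2}$ and $\e>0$. Apply Proposition \ref{prop:renorm} at $\xi_0$
and then at the origin, a number of times depending only on $\e$ and the data, and
divide by $\sqrt{f(\xi_0)}$. We obtain a solution $w$ in $Q_1$ with $|w|\le MK_0$,
whose right hand side satisfies $|\sqrt f-1|\le\e\|\xi\|^\beta$. The Taylor polynomial
$P$ of its replacement satisfies
\[
|\cH(P)|\le N,\qquad|w-P|\le\e+N\rho^3\quad\text{in }Q_\rho,\ \rho\le1/4,
\]
with $N=N(M)$. Choose $\rho$ so that $\eta=2N\rho$ satisfies $\eta\le1$ and
$C_N\eta\sum_{k\geq0}r^{k\beta}\le N$, and then take $\e=\min\{N\rho^3,r^3\eta\}$. The
claim applies successively to the rescalings of $w$ by $\rho r^kI$, with
$\eta r^{k\beta}$ in place of $\eta$. Scaled back, the resulting polynomials converge
to some $P_\infty$ with $|w-P_\infty|\le C\|\xi\|^{2+\beta}$. The change of variables
from $u$ to $w$ is controlled by the data, so $u$ has such an expansion uniformly in
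$\xi_0$.
\end{proof}

We can now prove the main result.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\Hs^1$ be open and let $F\in C^\infty(\Omega\times\R\times\R^2)$ be
positive. Then every $\cH$--convex viscosity solution of
\[
\det\cH(u)=F(\xi,u,\nabla_Hu)
\]
belongs to $C^\infty(\Omega)$. Moreover, if $\Omega'\Subset\Omega''\Subset\Omega$ and
$|u|\le K$ in $\Omega''$, then
\[
\|u\|_{C^k(\Omega')}\le C(k,K,F,\Omega',\Omega'')\qquad\text{for every }k.
\]
\end{theorem}

\begin{proof}
By (P3), $\det\cH(u)$ is locally between two positive constants in the viscosity
sense, and by Theorem \ref{thm:vertical} $u_t$ is locally bounded. So near each point
a rescaling of $u$ belongs to $\cS(K')$ for suitable $M$ and $K'$. Theorem
\ref{thm:C1} gives $u\in\Gamma^{1,\alpha}$ there. Hence $u$ is a solution of
$\det\cH(u)=f$ with $f=F(\xi,u,\nabla_Hu)\in\Gamma^{0,\alpha}$, and Theorem
\ref{thm:schauder} gives $u\in\Gamma^{2,\alpha}$, the equation holding pointwise.
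Lemma \ref{lm:bootstrap} completes the proof. Each of these steps comes with an
estimate.
\end{proof}

\begin{corollary}
Let $\Omega$ be as in {\rm(P4)}, $0<f\in C(\bar\Omega)\cap C^\infty(\Omega)$, and
$\varphi\in C(\p\Omega)$. There is a unique $\cH$--convex
$u\in C(\bar\Omega)\cap C^\infty(\Omega)$ with $\det\cH(u)=f$ in $\Omega$ and
$u=\varphi$ on $\p\Omega$.
\end{corollary}

\subsection{Entire solutions}

\begin{theorem}\label{thm:entire}
For a solution $u$ of $\det\cH(u)=1$ in all of $\Hs^1$ the following are equivalent:
\begin{enumerate}
\item $|u(\xi)|\le C(1+\|\xi\|^2)$ for some $C$;
\item $u_t$ is bounded;
\item $u=P(z)+ct$ with $P$ a quadratic polynomial.
\end{enumerate}
There are smooth entire solutions that are not polynomials.
\end{theorem}

\begin{proof}
Clearly (3) implies (1). Theorem \ref{thm:vertical}, applied to
$\rho^{-2}u(\rho z,\rho^2t)$, shows that (1) implies (2).

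Assume (2). Move an arbitrary point to the origin and subtract the support there. Since
$\cH(u)>0$, convexity on rays gives $u(z,0)\to\infty$ as $|z|\to\infty$. So for every
$h>0$ Lemma \ref{lm:section} yields a rescaling in $\cS(K_0)$ with $\det A\ge ch$.
Theorem \ref{thm:one} then gives $|u_{tt}(0)|\det A\le C(M)$. Letting $h\to\infty$ we
get $u_{tt}\equiv0$, and so $u=P(z)+t\,c(z)$. Now $\cH(u)-tD^2c$ is independent of $t$
and $\cH(u)\ge0$, which forces $D^2c=0$. Being bounded, $c$ is constant, and (3) follows
from J\"orgens' theorem.

For the last statement let $u=t^2+w(|z|)$. With $r=|z|$, the eigenvalues of $\cH(u)$ are
$w''$ and $w'/r+8r^2$. Writing $w'(r)=r\psi(r^2)$, the equation becomes
\[
2s\psi'(s)=\frac1{\psi+8s}-\psi,\qquad\psi(0)=1 .
\]
This is a Briot--Bouquet equation with characteristic exponent $-1$, so it has an
analytic solution near $s=0$. The solution continues for all $r>0$, since $w'>0$ and
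$0<w''\le1/(8r^2)$. The function $w'$ is bounded and not constant, so $u$ is not a
polynomial.
\end{proof}

\end{document}
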